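# Quasiminimality of the complex field with Weierstrass functions and abelian exponentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Zilber's quasiminimality conjecture for abelian varieties. Every subset of $\mathbb C$ definable from the field operations and the exponential maps of complex abelian varieties is countable or cocountable. The proof rests on an existence theorem for exponential equations, which also gives exponential-algebraic closedness for every simple abelian variety. No transcendence conjecture is assumed.

## 1. Introduction

Kirby [K10] proved that exponential algebraic closure is a pregeometry and that Schanuel's inequality holds over closed subfields. The question behind that work is Zilber's [Zi]: is the complex exponential field *quasiminimal*, that is, is every definable subset of $\mathbb C$ countable or cocountable? The question is also posed for Weierstrass functions and abelian exponentials in [BK] and [K19, Conjecture 8.2]. We answer it for these functions.

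**Theorem A.** *The expansion of $(\mathbb C,+,\cdot)$ by the graphs of the exponential maps of all complex abelian varieties is quasiminimal. In particular, for every Weierstrass function $\wp$, the structure $(\mathbb C,+,\cdot,\wp)$ is quasiminimal and does not define $\mathbb R$.*

We use the following notation.

- Varieties are irreducible, and *subgroup* means abelian subvariety. An abelian variety has countably many subgroups.
- Lie algebras are denoted by gothic letters.
- $TA=\mathfrak a\times A$ has coordinates $(x,y)$, and $\Gamma_A\subset TA$ is the graph of $\exp$.
- For a subgroup $B$, the symbols $x/B$ and $y/B$ denote images modulo $B$. For a variety $V$ in $TA$ or in $A$, $V/B$ is the Zariski closure of its image.

**Theorem B.** *Let $V\subset TA$ be a variety of dimension $\dim A$ on which $x$ is not constant. Suppose that $\dim V/B>\dim A/B$ for every subgroup $B\ne0,A$. Then $V\cap\Gamma_A$ is Zariski dense in $V$.*

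This covers the varieties usually called perfectly rotund. For simple $A$ the condition on subgroups is empty, and cutting by general hyperplanes gives the following.

**Corollary C.** *If $A$ is simple, then $\Gamma_A$ meets every variety $V\subset TA$ with $\dim V\ge\dim A$ and $x$ nonconstant in a Zariski dense set. Thus exponential-algebraic closedness holds for subvarieties of $TA$.*

**Previous results.** Bays and Kirby [BK] reduced quasiminimality, for $\mathbb G_m$ or a simple abelian variety, to exponential-algebraic closedness for all its powers. For abelian varieties, closedness was known when $V$ dominates $\mathfrak a$ (Aslanyan–Kirby–Mantova [AKM]) and when $V$ is the product of an affine subspace and a subvariety of $A$ (Gallinaro [Ga]). Aslanyan [As] recently proved the modular analogue of closedness. Quasiminimality was known for blurred exponentiation [K19] and complex powers [GK]. It fails for some entire functions [De].

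**What is not proved.** Zilber's conjecture for the ordinary exponential remains open: our proof uses compactness of $A$ throughout. We also do not prove closedness for varieties with $\dim V/B=\dim A/B$ for some $B\neq 0,A$. Theorem A does not need that case.

**Method.** We solve $y=\exp x$ along a flag of subgroups, from the most slowly varying coordinates to the fastest. After rescaling, each step becomes a linear problem (Lemma 2.4). Section 4 finds suitable scales, and Section 5 finds a suitable order for the variables. Section 6 proves Theorem B, and Section 7 deduces Theorem A.

## 2. Consequences of Ax–Schanuel

Let $\omega=dy-dx$, an invariant $\mathfrak a$-valued form on $TA$. Let $W$ be a variety with a morphism to $TA$. An *integral manifold* is a connected complex submanifold $S\subset W$ on which $\omega$ vanishes. Its *group* is the smallest subgroup $H$ such that $x/H$ is constant on $S$. Where $W$ is smooth and $\omega$ has constant rank, $\ker\omega$ defines a foliation, whose leaves we call *leaves*. We use two known theorems.

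**(AS)** [Ax] An integral manifold $S$ with group $H$ satisfies $\dim S^{\rm Zar}\ge\dim H+\dim S$. The case of a morphism follows from that of a subvariety of $TA$ by adding fibre dimensions.

**(UAS)** [K09, Theorem 4.3] For each algebraic family of subvarieties $W_c\subset TA$ there is a finite set of proper subgroups with the following property. If $S\subset W_c$ is integral and $\dim W_c<\dim A+\dim S$, then the group of $S$ lies in one of them.

**Lemma 2.1.** *Let $W\subset TA$ be a variety, and let $H$ be the smallest subgroup with $dx(\ker\omega)\subset\mathfrak h$ generically. The generic rank of $\omega$ is*
$$\dim H+\dim W/H=\min_B\,(\dim B+\dim W/B).$$

*Proof.* The rank is at most $\dim B+\dim W/B$ for every $B$. A very general leaf $S$ has group $H$ and lies in a general fibre of $W\to W/H$. So (AS) gives $\dim W-\dim W/H\ge\dim H+\dim S$. ∎

**Lemma 2.2.** *Suppose $W\to TA$ satisfies $\dim W/B>\dim A/B$ for all $B\ne A$. There is a dense smooth Zariski open $W^\circ\subset W$ on which $\omega$ is surjective and every leaf is Zariski dense in $W$.*

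*Proof.* By generic smoothness we may assume $W\subset TA$. Lemma 2.1 gives $H=A$, so $\omega$ is generically surjective. Apply (UAS) to the sections of $W$ by affine hyperplanes in $x$. For each of the resulting subgroups $B$, remove the proper closed set where $dx(\ker\omega)\subset\mathfrak b$.

Suppose a leaf through a remaining point has group $B\ne A$. The dimension hypothesis makes $x/B$ nonconstant on $W$, so the leaf lies in a proper hyperplane section. This contradicts (UAS). Thus its group is $A$, and it is dense by (AS). ∎

For $Y\subset A$ put $c_Y(B)=\dim A/B-\dim Y/B$. Consider the following data:

- an abelian variety $P$ and a complex subspace $L\subset\mathfrak p$;
- a product $Y=\prod Y_j\subset A=\prod A_j$;
- a variety $Z\subset P\times\mathfrak a$, with coordinates $(y,x)$.

Write $Z/(Q,B)$ for the closure of the image of $Z$ in $P/Q\times\mathfrak a/\mathfrak b$. For a tangent space $K\subset\mathfrak a$ of $Y$, let
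$$\mu_K=(dy\bmod L,\ dx\bmod K):T_zZ\longrightarrow\mathfrak p/L\oplus\mathfrak a/K .$$

**Lemma 2.3.** *For general $z$ and $K$, the cokernel of $\mu_K$ has dimension*
$$\max_{Q,B}\ \big[\dim\mathfrak p/(L+\mathfrak q)+c_Y(B)-\dim Z/(Q,B)\big].$$
*The maximum is attained with $B=\prod B_j$, where $B_j\subset A_j$.*

*Proof.* On $W=L\times Z\times Y\subset T(P\times A)$, the form $\omega$ has the same cokernel as $\mu_K$. Given $H\subset P\times A$, let $Q$ be its image in $P$ and $B=(H\cap A)^\circ$. Filtering the tangent space of $W$ by those of $Y$ and $Z\times Y$ gives $\dim W/H\ge\dim W/(Q\times B)$. The formula now follows from Lemma 2.1.

Let $F$ be a component of a very general fibre of $Y\to Y/B$. Replacing $B$ by the subgroup generated by $F-F$ preserves $\dim Y/B$, so it does not decrease the bracket. The space $T_bY+\mathfrak b$ is constant for general $b\in F$. Since $Y$ is a product, this space contains the tangent spaces of each projection $\operatorname{pr}_jF$. Hence it contains the Lie algebra of $B^+=\prod\operatorname{pr}_jB$. So $c_Y(B^+)=c_Y(B)$, and replacing $B$ by $B^+$ does not decrease the bracket. ∎

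Call $Z$ **balanced** for $(L,Y)$ if $\mu_K$ is generically bijective. Equivalently,
$$\dim Z/(Q,B)\ge\dim\mathfrak p/(L+\mathfrak q)+c_Y(B)\tag{1}$$
for all $Q$ and all product subgroups $B$, with equality at $(0,0)$. This depends on the $Y_j$ only through the functions $c_{Y_j}$. By the Lefschetz principle, the equivalence also holds for $Z$ over an algebraically closed extension of $\mathbb C$.

The next lemma is a density form of Gallinaro's theorem [Ga], and its use of homology follows his approach.

**Lemma 2.4.** *Let $L\subset\mathfrak a$ be a complex subspace contained in no $\mathfrak b\ne\mathfrak a$. Let $Y\subset A$ be a closed variety with $L+T_yY=\mathfrak a$ generically. For every $a\in A$, the set $(a+\exp L)\cap Y$ is Zariski dense in $Y$.*

*Proof.* Cutting $Y$ by general hyperplanes, we may assume $\dim Y=\dim\mathfrak a/L$. Suppose the intersection lies in a proper closed $D\subset Y$. Enlarge $D$ to contain the points where $Y$ is singular or not transverse to $L$. Let $G$ be the real torus $\overline{\exp L}$. The set $(Y\setminus D)+\exp L$ is open and $\exp L$-invariant, hence $G$-invariant. Therefore $(a+G)\cap Y\subset D$.

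Take a resolution $\tilde Y$ of $Y$ and the map $f:\tilde Y\to A/G$. Let $\eta$ be a constant real form on $\mathfrak a/L$ restricting to a volume form on $\mathfrak g/L$. Then $\eta\wedge f^*\mathrm{vol}$ comes from a volume form on the complex space $\mathfrak a/L$, so its integral over $\tilde Y$ is nonzero. Regular fibres of $f$ are homologous, so $\eta$ has nonzero integral over each of them.

The fibre over $a$ is a compact real analytic set. It is a deformation retract of a neighbourhood, which contains regular fibres. So it carries a subanalytic cycle on which $\eta$ has nonzero integral. We obtain a real analytic germ $S\subset D\cap(a+G)$ whose tangent space maps onto $\mathfrak g/L$. Its complex analytic closure $S'\subset D$ is tangent to $\mathfrak g_{\mathbb C}=\mathfrak g+i\mathfrak g$ and has dimension at least $\dim\mathfrak g_{\mathbb C}/L$.

Let $B$ be the smallest subgroup with $S'$ in a coset of $B$. Then $\mathfrak g\subset L+\mathfrak b$, so the image of $G$ in $A/B$ is a complex subtorus. The hypothesis on $L$ forces $L+\mathfrak b=\mathfrak a$. Apply (AS) to the graph of a logarithm over $S'$:
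$$\dim(\mathfrak g_{\mathbb C}\cap\mathfrak b)+\dim D\ge\dim B+\dim\mathfrak g_{\mathbb C}/L .$$
Since $\mathfrak g_{\mathbb C}+\mathfrak b=\mathfrak a$, this says $\dim D\ge\dim\mathfrak a/L$, a contradiction. ∎

## 3. Standard parts

We work in an ultrapower ${}^*\mathbb R$ over a nonprincipal ultrafilter on $\mathbb N$. In Sections 3–6, *definable* means definable with parameters in ${}^*\mathbb R_{\rm an}$. Two nonzero numbers have the same *magnitude* if their ratio is finite and not infinitesimal. We write $a\ll b$ if $a/b$ is infinitesimal.

The set $\operatorname{st}S$ consists of the standard parts of the near-standard points of $S$. Every point of ${}^*A$ is near-standard, and $\exp$ is definable on every ball of finite radius. A *chart* is a definable holomorphic map on ${}^*\Delta$, where $\Delta$ is a standard ball. We shrink and recentre $\Delta$ freely. A finite-valued chart has a holomorphic standard part, compatibly with derivatives.

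**(N1)** If $S$ is definable, then $\operatorname{st}S$ is definable in $\mathbb R_{\rm an}$ and $\dim\operatorname{st}S\le\dim S$ [MS, vdD].

Applied to the boundary of $S$, this shows that if $\operatorname{st}S$ has interior then $S$ contains a ball of standard positive radius.

**(N2)** The definable closure of $\mathbb R$ and finitely many elements has countably many magnitudes. A definable function takes finitely many magnitudes at standard points.

The first assertion follows from the valuation inequality [vdD]. For the second, "having values of the same magnitude" is an equivalence relation on standard points which is $\mathbb R_{\rm an}$-definable by [MS]. It has countably many classes, hence finitely many.

**(N3)** Let $\Omega$ be a standard definable open subset of a product of an abelian variety and a vector space. Let $\mathcal Z\subset{}^*\Omega$ be definable, closed and complex analytic of pure dimension $m$. Then $\operatorname{st}\mathcal Z\cap\Omega$ is empty or analytic of pure dimension $m$. If $\mathcal D\subset\mathcal Z$ is definable, closed and analytic of smaller dimension, then outside an analytic subset of dimension $<m$, the set $\operatorname{st}\mathcal Z$ is locally parametrized by standard parts of charts in $\mathcal Z\setminus\mathcal D$.

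The first assertion is Bishop's theorem [Bi], since o-minimality bounds volumes locally. For the second, take $m$ general invariant 1-forms. Remove the points where $\operatorname{st}\mathcal Z$ is singular or the forms are dependent on it. Remove also the standard parts of $\mathcal D$ and of the corresponding locus in $\mathcal Z$. Near a remaining point, primitives of the forms make $\mathcal Z$ an unramified finite cover of a standard ball. Take one sheet.

We also use the definable Chow theorem [PS]: a closed analytic $\mathbb R_{\rm an}$-definable subset of an algebraic variety is algebraic.

## 4. The rescaling theorem

Fix standard data $P$, $L$ and $Y=\prod Y_j\subset A=\prod A_j$.

Given a flag of subgroups in each $A_j$, let $\operatorname{gr}A$ be the product of all successive quotients. For consecutive terms $B\supset B'$ in $A_j$, take a component of a very general fibre of $Y_j/B'\to Y_j/B$ and translate it into $B/B'$. The product of these pieces is $\operatorname{gr}Y$. The homology classes and the functions $c$ of the pieces do not depend on the choices. If $K$ is a very general tangent space of $Y$, then $\operatorname{gr}K$ is a very general tangent space of one choice of $\operatorname{gr}Y$.

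**Lemma 4.1.** *A standard variety is balanced for $(L,\operatorname{gr}Y)$ if and only if $\mu_{\operatorname{gr}K}$ is generically bijective on it for some very general tangent space $K$ of $Y$.*

*Proof.* Sufficiency is clear. For necessity, the determinant of $\mu$ is multilinear in the Plücker vectors of the tangent spaces of the pieces. The span of these vectors for a piece depends only on its homology class, because an invariant holomorphic form $\alpha$ of top degree vanishes on it exactly when $\int\alpha\wedge\bar\alpha=0$. So we can choose the point of $Y$ one quotient at a time, keeping the determinant nonzero. ∎

A **scaling** consists of a decomposition of each $A_j$ into subgroups, up to isogeny, and a positive weight in ${}^*\mathbb R$ for each summand. It defines a diagonal map $N$ of ${}^*\mathfrak a$, acting trivially on $P$. Before taking standard parts we always make weights of the same magnitude equal. The sums of the summands whose weights exceed a given bound form a flag in each $A_j$. For these flags,
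$$\operatorname{st}(N^{-1}K)=\operatorname{gr}K .$$
Call $N$ **good** for $Z$ if $\operatorname{st}(N^{-1}Z)$ has a component balanced for $(L,\operatorname{gr}Y)$.

**Proposition 4.2.** *Let $Z\subset P\times\mathfrak a$ be a closed balanced algebraic variety over ${}^*\mathbb C$. For every $R\in{}^*\mathbb R_{>0}$ there is a good scaling with all weights at least $R$.*

The idea of modifying a scaling along a destabilizing subgroup, used in Step 4, comes from Langton's semistable reduction [La].

### Step 1. Boxes

Let $x_0\in{}^*\mathfrak a$, let $N$ be a scaling, and let $M$ be a linear automorphism of ${}^*(\mathfrak p/L)$. Given $y_0\in{}^*P$ and a standard very general $K$, put
$$\Psi(y_0+\exp\eta,\ x)=\big(M^{-1}(\eta\bmod L),\ \pi N^{-1}(x-x_0)\big).$$
Here $\eta$ ranges over a fixed small standard ball, and $\pi$ is the orthogonal projection with kernel $N^{-1}K$, written in orthonormal coordinates.

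Call $(N,M)$ a **box** centred at $x_0$ if, for some $y_0$, $K$ and standard $\varepsilon>0$:

- $\|M\|\le1/\varepsilon$;
- the image under $\Psi$ of the part of $Z$ where $|N^{-1}(x-x_0)|$ and $|\Psi|$ are at most $1/\varepsilon$ contains a ball of radius $\varepsilon$.

For a fixed decomposition, $K$ and $\varepsilon$, this is a definable condition, uniformly in these standard data. By (N1), a good $N$ gives a box $(N,\mathrm{id})$ centred at $0$.

### Step 2. The limit of a box

By definable choice and (N1), $\Psi$ has an inverse chart $\varphi$ on some standard ball. Move $y_0$ so that $\eta=0$ at the centre of this chart. Let $Q$ be the smallest subgroup such that $\operatorname{st}\eta$ takes values in $\mathfrak q$ on the chart. Put $\mathfrak e=\mathfrak p/(L+\mathfrak q)$.

Write the composite of $M$ with the projection to $\mathfrak e$ as $M'E$, where $E$ has orthonormal rows and $M'$ is an automorphism of ${}^*\mathfrak e$. Then $M'$ is infinitesimal and $|\det M|/|\det M'|$ is finite. Put $h=M'^{-1}(\eta\bmod L+\mathfrak q)$. This function is defined wherever $(y-y_0)/Q$ lies in a small standard neighbourhood of $0$.

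Let $\tilde Z$ be the image of that part of $Z$ under $(y-y_0,\ h,\ N^{-1}(x-x_0))$. By (N3) and definable Chow, $\operatorname{st}\tilde Z\cap(Q\times\mathfrak e\times\mathfrak a)$ is algebraic of dimension at most $\dim Z$. It contains the Zariski closure $\bar Z$ of the standard part of the chart.

**Claim.** *$\bar Z$ dominates $\mathfrak e$, and the components of its general fibres are balanced for $(L\cap\mathfrak q,\operatorname{gr}Y)$.*

Dominance holds because $\operatorname{st}E$ is surjective. Fix $Q_1\subset Q$ and a product subgroup $B\subset\operatorname{gr}A$. On the limit chart, $(\eta\bmod L+\mathfrak q_1,\ h)$ is an affine function of the first block of coordinates of $\Psi$. Let $\rho$ be its rank. In the second block, $c_{\operatorname{gr}Y}(B)$ independent linear forms factor through $x/B$. So the image of the limit chart under $(\eta/Q_1,\ y/Q_1,\ h,\ x/B)$ has dimension at least $\rho+c_{\operatorname{gr}Y}(B)$.

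By (AS), its Zariski closure has dimension at least $\dim Q/Q_1+\rho+c_{\operatorname{gr}Y}(B)$. For fixed $h$, the coordinate $\eta/Q_1$ lies in an affine space of dimension
$$\dim\big((L\cap\mathfrak q+\mathfrak q_1)/\mathfrak q_1\big)+\rho-\dim\mathfrak e .$$
Forgetting this coordinate, the image of $\bar Z$ under $(y/Q_1,h,x/B)$ has dimension at least
$$\dim\mathfrak e+\dim\mathfrak q/(L\cap\mathfrak q+\mathfrak q_1)+c_{\operatorname{gr}Y}(B).$$
This gives (1) for the fibres. Equality at $(0,0)$ follows from $\dim\bar Z\le\dim Z$. The claim is proved.

In particular, if $\mathfrak e=0$ and $N^{-1}x_0$ is finite, then $N$ is good. If $M=\mathrm{id}$ then $\mathfrak e=0$, since $M'$ is infinitesimal. Thus $N$ is good exactly when $(N,\mathrm{id})$ is a box centred at $0$.

### Step 3. Families

**(F)** *Let $Z_u$ be components of members of a definable family of algebraic sets, with $u$ in a nonmeagre set of standard points. Allow $L$ to depend on $u$. If each $Z_u$ has a good scaling with weights at least $R$, then one such scaling is good for a nonmeagre set of $u$.*

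By the last sentence of Step 2, the weights can be chosen in the definable closure of $\mathbb R$, $R$ and the parameters of the family. By (N2), only countably many decompositions and magnitudes occur. This proves (F).

### Step 4. Maximal boxes

Let $p\in Z$ be a smooth point at which $\mu_K$ is bijective for some standard very general $K$. We show that there is a box centred at $x(p)$.

The space $T=dx(\ker(dy\bmod L))$ at $p$ is complementary to $K$. Let $\theta(N,K)\in[0,1]$ be the absolute determinant formed from orthonormal bases of $N^{-1}T$ and $N^{-1}K$. Its supremum over the weights is a definable function of the decomposition and $K$. By (N2), we can choose $N$ and $K$ so that $\theta$ has maximal magnitude.

Suppose $\theta$ is infinitesimal. By maximality and Lemma 4.1, $\bar T=\operatorname{st}(N^{-1}T)$ is not balanced for $\operatorname{gr}Y$, with $P=0$. By (1), some product subgroup $B\subset\operatorname{gr}A$ satisfies
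$$\dim(\bar T\cap\mathfrak b)+\dim(\operatorname{gr}K\cap\mathfrak b)>\dim B .$$
Choose the decomposition so that $B$ is a sum of summands. Multiplying their weights by a large standard $\lambda$ multiplies $\theta$ by at least $c\lambda$, where $c>0$ is standard and independent of $\lambda$. This contradicts maximality.

So $\theta$ is not infinitesimal. By the inverse function theorem, $(tN,t'\,\mathrm{id})$ is a box for sufficiently small $t$ and then sufficiently small $t'$.

Define the *size* of a box as $|\det M|$ times the minimum of $R$ and the weights of $N$. By (N2) again, some box centred at $x(p)$ has size of maximal magnitude. Call it *maximal*.

### Step 5. Enlargement

*Take a maximal box, with $R\ge|x(p)|$. Suppose the proposition holds for the data $(Q,L\cap\mathfrak q,\operatorname{gr}Y)$, or that $\mathfrak e=0$ and it holds for $\bar Z$. Then it holds for $Z$ and $R$.*

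Let $\lambda$ be infinite. Apply the hypothesis and (F) to the fibres of $\bar Z$ over $h=\lambda u$. This gives a scaling $N'$ of $\operatorname{gr}A$, with infinite weights, which is good for a nonmeagre set of $u$. Consider the map on $\bar Z$ given by
$$\big(\log y\bmod L\cap\mathfrak q,\quad h/\lambda,\quad N'^{-1}x\bmod N'^{-1}\operatorname{gr}K\big).$$
Apply Lemma 4.1 to the refined flags, choosing $K$ from a countable dense set. For some $K$ and some local logarithm, the image of a region where $h/\lambda$ and $N'^{-1}x$ are bounded has standard part with interior. By (N1) that image contains a ball of standard radius $\varepsilon$.

By transfer, for every standard $k$ the same holds, with the same $\varepsilon$ and bounds, for a standard $\lambda_k\ge k$ and a standard scaling $N_k$ with weights at least $k$. Let $M_k$ be the identity on $(L+\mathfrak q)/L$ and $\lambda_kM'$ on a complement.

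Every point of $\bar Z$ is infinitely close to a point of $\tilde Z$. Hence, for all standard $k$, the image defining the box condition for $(NN_k,M_k)$ is $1/k$-dense in a ball of fixed standard radius, with fixed standard bounds. By overspill this holds for some infinite $k$. By (N1), $(NN_k,M_k)$ is then a box.

Its size is infinitely larger than that of $(N,M)$, unless $\mathfrak e=0$ and no weight of $N$ is $\ll R$. So these two conditions hold. By Step 2, a finite multiple of $N$ is the required scaling.

### Step 6. Induction

We use induction on $\dim P$ and, for fixed $\dim P$ and $\dim A$, descending induction on the number of nonzero factors of $A$. By Step 5 it suffices to treat standard $Z$, since $\bar Z$ is standard and $\mathfrak e=0$ when $Q=P$.

Let $G$ be the group of affine automorphisms of $\mathfrak a$ whose linear part is scalar on each factor. Suppose there is a standard counterexample $Z$. Choose it of least degree in $P\times\mathbb P(\mathfrak a\oplus\mathbb C)$, and then with $G$-orbit of least dimension.

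Let $Z^\circ\subset Z$ be the dense open set where some $\mu_K$ is bijective, and let $p\in{}^*Z^\circ$. Take a maximal box centred at $x(p)$, with $R\ge |x(p)|$ so large that the proposition fails. By Step 5 and induction, $Q=P$, the scaling $N$ is scalar on each factor, and $\bar Z$ is a counterexample.

Put $\sigma(x)=Nx+x(p)$. After undoing the translation in $P$, the variety $\bar Z$ is a component of the standard part of the cycle $\sigma^{-1}Z$. By minimality of the degree it is the whole cycle, so it lies in the closure of $GZ$ in the Chow variety. By minimality of the orbit dimension it lies in $GZ$. The orbit map is a submersion, so $\sigma^{-1}Z=gZ$ for a near-standard $g\in{}^*G$.

Thus $x(p)=(\sigma g)(g^{-1}0)$ is the image of a finite point under an element of the stabilizer of $Z$. Let $G_0$ be the identity component of that stabilizer. Every $G_0$-invariant polynomial in $x$ is therefore finite on ${}^*Z^\circ$. So it is bounded on $Z$, and hence **constant on $Z$**.

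After a change of origin, $G_0=U\rtimes T_0$, where $U$ is a vector space of translations and $T_0$ is a diagonal torus. The spaces $\mathfrak a$, $U$ and a general $K$ decompose under the characters $\chi$ of $T_0$. Call $\chi$ *active* if $U_\chi+K_\chi\ne\mathfrak a_\chi$. For active $\chi$, choose a nonzero linear form $\ell_\chi$ on $\mathfrak a_\chi$ killing $U_\chi+K_\chi$. These forms are algebraically independent on $Z$, since $\mu_K$ is surjective.

A nontrivial relation $\sum n_\chi\chi=0$ among active characters, with integers $n_\chi\ge0$, would make $\prod\ell_\chi^{n_\chi}$ constant on $Z$. So there is no such relation. By separation of convex sets, some cocharacter $\nu$ of $T_0$ is positive on all active characters.

Give the active spaces the weights $s^{\langle\chi,\nu\rangle}$, with $s$ large and infinite. Give the other spaces weights larger than all standard powers of $s$. Since $\nu(s)$ preserves $Z$, the set $\operatorname{st}(N^{-1}Z)$ contains
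$$Z_{\rm act}\times\prod_{\chi\ \rm inactive}U_\chi ,$$
where $Z_{\rm act}$ is the closure of the projection of $Z$ forgetting the inactive spaces. The map $\mu_K$ is generically surjective on this variety, so by dimension it is a balanced component. The weights can be arbitrarily large, so $Z$ is not a counterexample. This proves Proposition 4.2. ∎

## 5. Schedules

Fix $V\subset TA$ as in Theorem B. Let $t(B,C)$ be the transcendence degree of the subfield $\mathbb C(y/B,\,x/C)$ of $\mathbb C(V)$.

Consider a chain of subgroups $B_0\supset B_1\supset\cdots$, eventually zero and with repetitions allowed, and an integer $r\ge1$. Put $A_k=B_{k-1}/B_k$. Let $V_k$ be the closure of the image of $V$ under $(y/B_k,\ x/B_{k+r})$. Let $Z_k$ be a component of a very general fibre of $V_k\to V_{k-1}$, translated into $A_k\times\mathfrak a_{k+r}$. Then
$$\dim Z_k/(Q,C)=t(\tilde Q,\tilde C)-\dim V_{k-1},$$
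where tildes denote preimages in $A$.

A **schedule of delay $r$** is such a chain together with varieties $Y_k\subset A_k$, for $k\ge1$, subject to the following condition. Put $m_k(Q,C)=\dim Z_k/(Q,C)-c_{Y_{k+r}}(C)$. For all $k\geq1$ and $Q\subset A_k$ we require
$$\dim Y_k/Q=\min_Cm_k(Q,C),\qquad\dim Y_k=m_k(0,0).\tag{2}$$
Informally, $Y_k$ records the freedom left in the $k$-th block of $y$ after reserving what later equations need.

**Lemma 5.1.** *There is a schedule of delay $1$ with $B_0=B_1=A$.*

*Proof.* Consider decreasing chains $(B_k)_{k\in\mathbb Z}$ that equal $A$ for all sufficiently negative $k$ and $0$ for all sufficiently large $k$. Put
$$\Phi(B_\bullet)=\sum_k\big(t(B_k,B_{k+1})-\dim A/B_k\big).$$
The terms are nonnegative integers, and almost all vanish. Choose a chain minimizing $\Phi$, indexed so that $B_0=B_1=A$.

We construct $Y_k$ by descending induction, taking points for large $k$. Unwinding (2) for larger indices, $\min_Cm_k(Q,C)$ is the minimum of
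$$\sum_{j\ge k}\big(t(C_j,C_{j+1})-t(B_{j-1},B_j)\big)-\sum_{j>k}\dim B_{j-1}/C_j\tag{3}$$
over chains with $B_{j-1}\supset C_j\supset B_j$ and $C_k=\tilde Q$.

If $Q=A_k$, put $C_j=B_{j-1}$ for $j<k$. Then (3) equals $\Phi(C_\bullet)-\Phi(B_\bullet)$, so its minimum is $0$. If $Q=0$, put $C_j=B_j$ for $j<k$. Then (3) differs from $\Phi(C_\bullet)$ by a constant, so $m_k(0,\cdot)$ is minimized at $C=0$.

Let $K$ be a very general tangent space of $Y_{k+1}$. By Lemma 2.3 with $L=\mathfrak q$, the map $(y/Q,\ x\bmod K)$ on $Z_k$ has generic rank $\operatorname{codim}K+\min_Cm_k(Q,C)$. Taking $Q=A_k$ shows that $x\bmod K$ is dominant. Let $Y_k$ be the closure of the $y$-image of a component of its very general fibre. Then (2) holds. ∎

**Lemma 5.2 (splitting).** *Given a schedule of delay $r$, an index $1\le j\le r$ and a subgroup $Q_j\subset A_j$, there is a schedule of delay $r+1$ with the same $V_0$ and the following property. Among the first $r$ pairs, $(A_j,Y_j)$ is replaced by its two graded pieces for $A_j\supset Q_j\supset0$, and the others are unchanged.*

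*Proof.* For $k=j,j+r,\dots$, choose $Q_{k+r}$ minimizing $m_k(Q_k,\cdot)$. Insert the preimages of these subgroups in the chain, and replace the corresponding $Y_k$ by their graded pieces.

Transcendence degree is submodular, so $m_k$ is submodular under sums and connected intersections. Comparing $(Q,C)$ with $(Q_k,Q_{k+r})$ and using the choice of $Q_{k+r}$ gives
$$m_k(Q,C+Q_{k+r})\le m_k(Q,C)\quad\text{if }Q\supset Q_k,$$
$$m_k(Q,C\cap Q_{k+r})\le m_k(Q,C)\quad\text{if }Q\subset Q_k.$$
For the quotient piece, the new function $m$ is the restriction of $m_k$ to pairs containing $(Q_k,Q_{k+r})$. For the fibre piece, it is the restriction of $m_k-m_k(Q_k,Q_{k+r})$ to pairs contained in $(Q_k,Q_{k+r})$. The two inequalities give (2) for both. ∎

## 6. Proof of Theorem B

Fix a proper closed subset $D_V\subset V$. We find a point of $V\cap\Gamma_A$ outside it.

Given a schedule, split the flag of Lie algebras linearly. Write $x_0=x/B_0$, and let $x_j\in\mathfrak a_j$ be the other components of $x$. A **stage** consists of a schedule with $B_0\ne0$, a chart $\varphi:{}^*\Delta\to{}^*V_0$ and weights $1\ll N_1\ll\dots\ll N_r$, satisfying:

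**(a)** On the chart, $y/B_0=\exp x_0$. The ball $\Delta$ has dimension $d=\dim V_0-\dim A/B_0$. The chart lies in no standard proper subvariety of $V_0$.

**(b)** The functions $x_0-x_0(0)$ and $(x_j-x_j(0))/N_j$, for $1\le j\le r$, are finite on ${}^*\Delta$. Let $f_j$ be the standard parts of the latter, and put $f=(f_1,\dots,f_r)$.

**(c)** At a general point, $df$ is injective and its image is complementary to $K_1\oplus\dots\oplus K_r$, for general tangent spaces $K_j$ of $Y_j$.

Lemma 5.1 gives an initial stage, with $V_0$ and $\Delta$ points. We show how to impose the equation for $A_1$ and pass to a new stage.

### Preparation

**Case I: $f_1/B$ is nonconstant for every proper subgroup $B\subset A_1$.** This includes $A_1=0$. Put $P=A_1$ and $V'=V_0$.

**Case II: $f_1/B$ is constant for some proper subgroup $B\subset A_1$.** By (c), $Y_1/B=A_1/B$. Split $A_1$ at $B$ using Lemma 5.2, and renumber. Now $Y_1=A_1\ne0$, and $x_1$ has variation $\ll N_2$ on a smaller ball.

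Shrink the chart by the maximum of $1$ and this variation, rescale it to a standard ball, and divide the weights accordingly. Do this about a point where (c) holds. Then $x_1-x_1(0)$ is finite and $N_2$ is still infinite. Choose any $N_1$ with $1\ll N_1\ll N_2$. We again have a stage, now with $f_1=0$.

By (2), $Z_1$ dominates $A_1$. So $V_1$ dominates
$$V'=V_0\times_{A/B_0}A/B_1 .$$
Lift the chart to $V'$ by setting $y/B_1=\exp(x/B_1)$. This lift is definable. Put $P=0$.

In this case $B_1\ne0$. Otherwise $V'=V$, so $\dim V/B_0\le\dim V_0=\dim A/B_0$. The hypothesis of Theorem B then forces $B_0=A$. Hence $V_0$ is a point and $x$ is constant on $V$, which is excluded.

Lemma 2.2 therefore applies to $V'\to T(A/B_1)$. By (a), some translate of the lifted chart under ${}^*A_1$ meets $V'^\circ$. By dimension, that translate contains an open piece of a leaf, so it is Zariski dense. Translation is an automorphism of $V'$. Hence the lifted chart lies in no standard proper subvariety of $V'$.

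### Choosing scales for the next variables

In both cases, identify the fibres of $V_1\to V'$ over the chart with subsets of $P\times\mathfrak a_{r+1}$. In Case I we use the coordinate $y_1=y/B_1-\exp x_0$, lifting $x_0$ by the linear splitting. This is definable by (b). The remaining equation for $A_1$ is $y_1=\exp x_1$ in Case I, and is empty in Case II.

Let $D\subset V_1$ be $D_V$ if $B_1=0$. Otherwise let it be the complement of the open set $V_1^\circ$ of Lemma 2.2. By (a) and (N1), shrink $\Delta$ so that $V_1\to V'$ is flat over the chart and $D$ is nowhere dense in each fibre.

For standard $u$ outside a meagre set, (c) holds at $u$, and each component $Z_u$ of the fibre has the same dimensions of projections as a very general fibre component. In Case I put
$$L(u)=df_1\{v:\ df_j(v)\in K_j\text{ for }2\le j\le r\}.$$
By (c), $L(u)\oplus K_1=\mathfrak p$. Thus
$$\dim\mathfrak p/(L(u)+\mathfrak q)\le\dim Y_1/Q\le m_1(Q,C),$$
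with equality at $(0,0)$. So $Z_u$ is balanced for $(L(u),Y_{r+1})$. In Case II the same holds with $L(u)=0$, by (2) with $Q=0$.

By Proposition 4.2 and (F), one scaling $N$ of $A_{r+1}$, with weights $\gg N_r$, is good for a nonmeagre set of $u$. Let
$$\mathcal D\subset\mathcal Z\subset{}^*(\Delta\times P\times\mathfrak a_{r+1})$$
be the pullbacks of $D\subset V_1$, rescaled by $N^{-1}$.

Choose $\bar u$ in this nonmeagre set, general enough for (N3) and Sard's theorem to apply to its fibre. In Case I also require that $df_1(\mathbb C^d)$ at $\bar u$ lies in the Lie algebra of no proper subgroup of $P$. These conditions exclude only a meagre set.

Let $\bar Z$ be a balanced component of $\operatorname{st}(N^{-1}Z_{\bar u})$. It has a dense Zariski open subset $\bar Z^\circ$ with two properties. First, $\mu$ is bijective on $\bar Z^\circ$. Second, near each $(\bar u,z)$ with $z\in\bar Z^\circ$, the set $\operatorname{st}\mathcal Z$ is smooth over $\Delta$ and is parametrized by the standard part of a chart in $\mathcal Z\setminus\mathcal D$.

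### Solving

Put $u=\bar u+v/N_1$, with $v$ finite, and evaluate all $df_j$ at $\bar u$. In Case I the standard part of the equation $y_1=\exp x_1$ is
$$y_1(z)=a+\exp(df_1(v)),\qquad z\in\bar Z,\qquad a=\operatorname{st}\exp x_1(\bar u).\tag{4}$$
Apply Lemma 2.4 to the subspace $df_1(\mathbb C^d)\supset L(\bar u)$ and the closure of $y_1(\bar Z)$. It gives a solution with $z\in\bar Z^\circ$, where (4) is submersive.

The implicit function theorem now gives a chart in $V_1\setminus D$ on which $y/B_1=\exp(x/B_1)$ holds exactly. Its standard part parametrizes the nearby solutions of (4). In Case II we obtain such a chart directly, since there is no equation. In both cases its dimension is $\dim V_1-\dim A/B_1$.

If $B_1=0$, we have found a point of ${}^*(\Gamma_A\cap V\setminus D_V)$, and transfer finishes the proof.

Otherwise, drop the first term of the schedule. Split $A_{r+1}$ along the flag of $N$ using Lemma 5.2. Take the weights $N_2/N_1,\dots,N_r/N_1$, followed by those of $N$. A zero block gets any sufficiently large weight. We check that this is a stage.

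Condition (a) holds because the new chart is open in a leaf in $V_1^\circ$. Condition (b) holds with limit functions $df_2(v),\dots,df_r(v)$ and the $x$-coordinates of $z$.

For (c), the dimensions agree by (2). Suppose a tangent vector $(\dot v,\dot z)$ to the limit chart maps into the sum of the chosen tangent spaces. Then $df_j(\dot v)\in K_j$ for $2\le j\le r$. By (4), $dy_1(\dot z)=df_1(\dot v)\in L(\bar u)$; in Case II both sides are zero. Bijectivity of $\mu$ gives $\dot z=0$. Hence $df_1(\dot v)=0$, and the old condition (c) gives $\dot v=0$.

### Termination

Each step lowers $\dim B_0+\dim B_r$, unless $A_1=A_{r+1}=0$. In that case there is no splitting, and the finite chain becomes shorter. So the process reaches $B_1=0$. This proves Theorem B. ∎

## 7. Proof of Theorem A

We follow the predimension method of Hrushovski, Zilber [Zi] and Bays–Kirby [BK], working over a closed base as in [K10]. We give the argument in full, because we allow all abelian varieties and use only Theorem B.

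### Configurations

Fix a formula. Choose a countable algebraically closed field $k\subset\mathbb C$ over which its parameters, abelian varieties and coordinates are defined. Enlarging $k$ countably many times, we arrange the following. For all $A$ and $W\subset TA$ defined over $k$, every isolated point of $W\cap\Gamma_A$ is $k$-rational. In particular, a point of $\Gamma_A$ is $k$-rational if either coordinate is.

From now on all abelian varieties are defined over $k$. Each $\Gamma_A\cong\mathfrak a$ is uniquely divisible, and $\gamma/m$ denotes division in $\Gamma_A$.

A **configuration** is a point $\gamma\in\Gamma_A$ such that $\gamma/B$ is not $k$-rational for any subgroup $B\ne A$. We allow $A=0$. Put
$$\delta(\gamma)=\operatorname{trdeg}_kk(\gamma)-\dim A .$$
The span $\langle\gamma\rangle$ consists of all points $\phi(\gamma/m)+\kappa$, where $\phi$ is a homomorphism to an abelian variety $A'$, $m\ge1$ and $\kappa\in\Gamma_{A'}(k)$. The number $\delta(\gamma)$ depends only on the span.

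An *extension* of $\gamma$ is a configuration $(\gamma,\beta)$. By Poincaré reducibility, the span of $\gamma$ together with finitely many further points is the span of an extension.

**Lemma 7.1.** *A configuration $\gamma\in\Gamma_A$ with $A\ne0$ has $\delta(\gamma)\ge1$.*

*Proof.* Take a counterexample with $\dim A$ least, and let $W$ be its locus over $k$. If $\omega$ is injective at $\gamma$, then $\gamma$ is isolated and hence $k$-rational, which is impossible. Otherwise Lemma 2.1 gives $H\ne0$ with
$$\dim W/H<\dim W-\dim H\le\dim A/H .$$
Then $H\ne A$, and $\gamma/H$ is a smaller counterexample. ∎

**Lemma 7.2.** *For a configuration $\gamma$ there is $m\ge1$ such that the locus of $\gamma/m$ has irreducible preimage under multiplication by every positive integer.*

*Proof.* Let $W$ be the locus of $\gamma$. The differences of points of its projection generate $A$. By the Albanese property, $H_1(W^{\rm sm},\mathbb Z)$ has image of finite index in $H_1(A,\mathbb Z)$. This index bounds the number of components of $[m]^{-1}W$. Choose $m$ maximizing that number. ∎

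Call $\gamma$ **strong** if no extension has smaller $\delta$. Call two strong configurations $\gamma,\gamma'\in\Gamma_A$ **matched** if $\gamma/m$ and $\gamma'/m$ have the same locus over $k$ for all $m$.

A matched pair gives a $k$-isomorphism $\sigma:k(\langle\gamma\rangle)\to k(\langle\gamma'\rangle)$. Any point of any $\Gamma_{A'}$ with coordinates in the first field lies in $\langle\gamma\rangle$, since otherwise adjoining it would lower $\delta$. The same holds for $\gamma'$. Hence $\sigma$ and its inverse preserve all the relations $\Gamma_{A'}$.

### Extending matched pairs

**Lemma 7.3.** *Let $\gamma,\gamma'$ be matched, and let $(\gamma,\beta)$ be an extension with $\delta(\gamma,\beta)=\delta(\gamma)$. Then $(\gamma,\beta)$ is matched with some $(\gamma',\beta')$.*

*Proof.* Say $\beta\in\Gamma_B$, and put $e=\delta(\gamma)$. Extensions with $\delta=e$ are strong. By induction on $\dim B$ and Poincaré reducibility, we may therefore assume that $\delta(\gamma,\beta/C)>e$ for all subgroups $C\ne0,B$.

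After dividing all points by an integer, Lemma 7.2 lets us assume that the locus $W$ of $(\gamma,\beta)$ has irreducible preimages under all multiplications. It then suffices to find $\beta'\in\Gamma_B$ such that $(\gamma',\beta')$ is generic in $W$ over $k$.

Extend $\sigma$ to algebraic closures. Let $V\subset TB$ be the image under $\sigma$ of the locus of $\beta$ over $k(\gamma)^{\rm alg}$. Then $\dim V=\dim B$, and $\dim V/C>\dim B/C$ for $C\ne0,B$. It is enough to find $\beta'\in V\cap\Gamma_B$ such that $(\gamma',\beta')$ is a configuration. Indeed, $\gamma'$ is strong, so such a $\beta'$ is generic in $V$.

If $x$ has a constant value $x'$ on $V$, then $V=\{x'\}\times B$. Take $\beta'=(x',\exp x')$. Being a configuration depends only on the $x$-coordinates, and these are conjugate under $\sigma$ to those of $(\gamma,\beta)$. So this choice works.

Otherwise Theorem B applies to $V$. By Lemma 7.1, Lemma 2.2 applies to $W$, and its proof gives an open set $W^\circ$ defined over $k$. Choose $\beta'\in V\cap\Gamma_B$ with $p=(\gamma',\beta')\in W^\circ$.

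Suppose $p$ is not a configuration. Take the smallest subgroup $H\subsetneq A\times B$ with $p\in\kappa+TH$ for some $\kappa\in\Gamma_{A\times B}(k)$. Since $\gamma'$ is strong, the locus $W_1\subset W\cap(\kappa+TH)$ of $p$ has dimension at least $\dim H+e$. The graph of $\exp$ has codimension $\dim H$ in $\kappa+TH$, so it meets $W_1$ in dimension at least $e$ at $p$.

The leaf of $W$ through $p$ has dimension exactly $e$. Its germ therefore lies in $W_1\ne W$. This contradicts Lemma 2.2. ∎

### Conclusion

Fix an elliptic curve $E$ over $k$, and write $\eta_c=(c,\exp_Ec)$. For strong $\gamma$, call $c\in\mathbb C$ *dependent on $\gamma$* if $\eta_c$ lies in the span of an extension with the same $\delta$.

Only countably many $c$ are dependent on $\gamma$. To see this, let $(\gamma,\beta)$ be such an extension, and let $V\subset TB$ be the locus of $\beta$ over $k(\gamma)^{\rm alg}$. Then $\dim V=\dim B$ and $\dim V/C\ge\dim B/C$ for all $C$. By Lemma 2.1, $\beta$ is isolated in $V\cap\Gamma_B$. There are countably many such $V$.

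If $c$ is not dependent on $\gamma$, then $(\gamma,\eta_c)$ is a configuration, and all its extensions have $\delta\ge\delta(\gamma)+1$. So it is strong, and $\eta_c$ is generic in $TE$ over $k(\gamma)$.

Let $\gamma,\gamma'$ be matched and let $c\in\mathbb C$. If $c$ is dependent on $\gamma$, Lemma 7.3 extends $\sigma$ to a field containing $c$. Otherwise choose any $c'$ not dependent on $\gamma'$. Then $(\gamma,\eta_c)$ and $(\gamma',\eta_{c'})$ are matched. By symmetry, the maps $\sigma$ form a back-and-forth system, so they preserve all formulas over $k$.

By Lemma 7.1, no $c\notin k$ is dependent on the trivial configuration. So $\eta_c$ and $\eta_{c'}$ are matched for all $c,c'\notin k$. The set defined by our formula therefore contains all of $\mathbb C\setminus k$ or none of it. Since $k$ is countable, Theorem A follows. ∎
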